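\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem*{levi}{Levi inequality}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\PP}{\mathbb P}
\newcommand{\Mt}{\widetilde M}\newcommand{\T}{\mathcal T}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Lip}{Lip}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
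\title[Levi motion and completeness]{Levi Motion and Completeness of Holomorphic Riemannian Threefolds and Flat Hermite--Lorentz Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every compact complex threefold with a holomorphic Riemannian metric of constant curvature is complete. Combined with a theorem of Dumitrescu and Zeghib, this shows that a compact threefold carrying any holomorphic Riemannian metric is covered by $\C^3$ or by $\SL(2,\C)$. We also prove the Markus conjecture for linear holonomy in $\mathrm U(n,1)$, in $\mathrm{Sp}(n,1)\mathrm{Sp}(1)$, and in a family of other linear groups of real rank one. In particular, closed flat Hermite--Lorentz manifolds are complete. These completeness statements were known when the developing map is injective, and we remove that hypothesis. The proofs follow the bounded Levi part of divergent holonomy. It moves the boundary of the universal cover along explicit trajectories, and an extremal argument shows that these trajectories must be parallel.
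\end{abstract}
\maketitle

\section*{Introduction}

Must a closed manifold of constant curvature be complete when its metric is not positive definite? Carri\`ere proved that it must in the flat Lorentzian case~\cite{Carriere}, and Klingler treated nonzero curvature~\cite{Klingler}. Their arguments use a feature of Lorentzian signature. A sequence of holonomy transformations flattens a small ball onto a real hypersurface, and real hypersurfaces separate. This makes the universal cover convex and its developing map injective.

For the complex analogues of these geometries the flattened ball has real codimension two. It no longer separates, and the universal cover could wind around it in infinitely many sheets. Completeness has therefore been known for \emph{Kleinian} structures, those that are quotients of an open subset of the model. The table lists the main cases considered here.
\begin{center}\small
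\begin{tabular}{@{}lccl@{}}
\toprule
model & isotropy & codimension & completeness known for\\\midrule
$\R^{n,1}$ & $\mathrm O(n,1)$ & $1$ & all closed manifolds\\
$\C^{n,1}$ & $\mathrm U(n,1)$ & $2$ & Kleinian structures\\
$\mathbb H^{n,1}$ & $\mathrm{Sp}(n,1)\mathrm{Sp}(1)$ & $4$ & Kleinian structures\\
$\C^3$ & $\mathrm O(3,\C)$ & $2$ & Kleinian structures\\
$\SL(2,\C)$ & $\mathrm O(3,\C)$ & $2$ & Kleinian structures\\\bottomrule
\end{tabular}
\end{center}
We prove completeness in every row, with no assumption on the developing map. Throughout, \emph{complete} means that the developing map is a diffeomorphism onto the simply connected model.

\medskip
A holomorphic Riemannian metric is a holomorphic field of nondegenerate complex quadratic forms on the tangent spaces. In dimension three, the models of constant curvature are $\C^3$ and, up to scale, the group $\SL(2,\C)$ with its Killing form. The second model has many compact quotients, including the deformations constructed by Ghys~\cite{Ghys}. Whether every compact manifold modelled on these spaces is a quotient of the model was left open in~\cite{DZ,Tholozan}.

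\begin{thmx}\label{thmA}
A compact complex threefold with a holomorphic Riemannian metric of constant sectional curvature is complete.
\end{thmx}

Dumitrescu and Zeghib proved that a compact connected complex threefold with a holomorphic Riemannian metric has a finite unramified cover carrying a holomorphic Riemannian metric of constant sectional curvature~\cite{DZ}. Theorem~\ref{thmA} turns their local models into a uniformization.

\begin{thmx}\label{thmB}
If a compact connected complex threefold carries a holomorphic Riemannian metric, then its universal cover is biholomorphic to $\C^3$ or to $\SL(2,\C)$.
\end{thmx}

The flat half of Theorem~\ref{thmA} is a case of the Markus conjecture, which predicts that closed affine manifolds with parallel volume are complete. Our argument applies to a larger family. Let $V$ be a Euclidean space. Let $L<\SL(V)$ be a connected closed subgroup, stable under transposition, with compact centre and real rank one. Choose a symmetric element $u_0$ of its Lie algebra on which the indivisible positive restricted root takes the value $1$. Call $L$ \emph{shallow} if the nonzero eigenvalues of $u_0$ on $V$ are $\pm\lambda$ for a single $\lambda\le1$.

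The groups $\mathrm U(n,1)$, $\mathrm{Sp}(n,1)\mathrm{Sp}(1)$ and $\SO(3,\C)$ are shallow in their standard modules. So is $\SO_0(n,1)$ in each nontrivial exterior power of $\R^{n,1}$, and so is its double cover in the spin modules.

\begin{thmx}\label{thmC}
A closed affine manifold whose linear holonomy is virtually contained in a shallow group is complete. In particular, closed flat Hermite--Lorentz manifolds are complete in every dimension.
\end{thmx}

Our argument has a parallel in an idea of Cano, L\'opez-Flores, Seade and Shaw~\cite{CLSS}. They show that the possible limits of moving points under a divergent sequence form the closure of a unipotent orbit, whose position is set by a bounded Levi factor. That factor cannot be read from the attracting flag, and it can decide questions of properness. Their theorems concern flag manifolds, and we use this point of view to describe the boundary leaves. In our setting each boundary point of the universal cover has an attracting flag, which we call its label. The point lies on a leaf made of unipotent orbits, indexed by a Levi coordinate. Varying that coordinate leaves all labels unchanged but moves boundary points relative to one another. On $\SL(2,\C)$, a label is a pair $(\xi,\eta)$, and the point sits at $\eta-a\xi$ when the Levi coordinate is $a$. Two boundary points cannot collide, and this has the following sharp consequence (Theorem~\ref{thm:levi}).

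\begin{levi}
For two boundary points $q,q'$ of a slice of the universal cover, with intrinsic distance $d$,
\[
|\xi(q)-\xi(q')|+|\eta(q)-\eta(q')|\le d(q,q').
\]
\end{levi}

The inequality holds across all sheets of the developing map, and it takes the place of convexity. It leads to an invariant foliation by complete leaves, which is incompatible with the invariant volume unless the structure is complete. In the flat case the same extremal argument shows that all labels are equal.

The closest earlier work is that of Tholozan~\cite{Tholozan}, who proved completeness of Kleinian structures on rank-one Lie groups and on complex flat models. He found the boundary leaves and used injectivity to prevent them from crossing. Diaf, Galiay and Hanounah recently treated Kleinian affine structures with parallel volume whose linear holonomy lies in an arbitrary semisimple group of rank one~\cite{DGH}, and Kleinian flat structures of signature $(2,2)$~\cite{DGH22}. Theorem~\ref{thmC} allows fewer representations than~\cite{DGH}, but it allows every developing map. The degeneration of balls goes back to Carri\`ere. Our last steps adapt Fried's half-space argument~\cite{Fried}, the volume obstruction of Goldman and Hirsch~\cite{GH}, and the volume argument in~\cite{Tholozan}.

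Section~\ref{sec:domains} describes the Levi motion in a model case and collects facts about Riemann domains. Section~\ref{sec:flat} proves Theorem~\ref{thmC}. Section~\ref{sec:levi} establishes the Levi inequality, and Section~\ref{sec:complete} derives completeness on $\SL(2,\C)$. Section~\ref{sec:cons} deduces Theorems~\ref{thmA} and~\ref{thmB} and lists the cases that remain open. Appendix~\ref{sec:app} proves the chain lemma used in both extremal arguments.

\section{Levi motion and Riemann domains}\label{sec:domains}

\subsection{A model computation}\label{sec:model}
Let $G=\SL(2,\C)$ act on $\PP^1=\C\cup\{\infty\}$. Write $T_b$ for the unipotent element acting by $z\mapsto z+b$, put $\T=\{T_b:b\in\C\}$, and let $P$ be the stabiliser of $0$. An element $g$ with $g(0)\ne\infty$ is uniquely $T_bp$ with $p\in P$, and $p(z)=az/(1+cz)$.

Conjugation by $z\mapsto tz$ sends $(b,a,c)$ to $(tb,a,c/t)$. As $t\to0$, points converging to $(b,a,0)$ can have any limit $(0,a,c)$. These limits form a unipotent orbit, and the bounded coordinate $a$ determines which orbit occurs. The orbits together fill the coset $P$. A two-sided translate of $P$ is a \emph{leaf} $\{g:g\xi=\eta\}$, and it meets $\T p$ at
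\begin{equation}\label{eq:stream}
b=\eta-p\xi.
\end{equation}
If $\xi\ne\xi'$ and $\eta\ne\eta'$, a suitable change of $a$ therefore makes the leaves $(\xi,\eta)$ and $(\xi',\eta')$ collide. On a universal cover, other leaves may lie between them. The results of this section allow us to deal with such obstacles.

\subsection{Lifted convex sets}
A \emph{Riemann domain} is a connected manifold $\Omega$ with a local diffeomorphism $b$ to a Euclidean space. Let $d$ be the induced path metric, $\overline\Omega$ the completion, and $\partial\Omega=\overline\Omega\setminus\Omega$. Put $\delta(x)=d(x,\partial\Omega)$. The map $b$ extends to $\overline\Omega$, and it is a diffeomorphism if $\partial\Omega$ is empty.

An open set $A$ \emph{lifts} if $b$ has a continuous section over $A$. We identify $A$ with its lift. For convex $A$ the section extends to a $1$-Lipschitz map $\overline A\to\overline\Omega$. The points of $\partial\Omega$ in its image are the \emph{contact points} of $A$. We use the following consequences of uniqueness and continuity of path lifting.
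\begin{enumerate}[label=(R\arabic*),nosep]
\item A path that starts in a lifted set $A$, and whose $b$-image lies in $A$, endpoint included, stays in the lift. It cannot end on $\partial\Omega$. If two lifted convex sets meet in $\Omega$, their union lifts.
\item A convex set lifts through $x$ if all its segments issuing from $b(x)$ lift. Hence a limit of convex sets lifted through points tending to $x$ lifts through $x$, if it contains $b(x)$ in its interior.
\item The ball $B_x$ of radius $\delta(x)$ about $b(x)$ lifts through $x$. It has a contact point if $\delta(x)<\infty$, and these contact points are dense in $\partial\Omega$.
\end{enumerate}

The next lemma is a version for Riemann domains of the classical relation between convexity and unique nearest points; compare~\cite[\S4]{Federer}.

\begin{lemma}\label{lem:half}
Suppose that $\partial\Omega\ne\varnothing$. The following are equivalent.
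\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item Every $B_x$ has exactly one contact point $q(x)$.
\item For every $x$ and every contact point $q$ of $B_x$, the half-space $H_x\supset B_x$ tangent at $b(q)$ lifts through $x$.
\end{enumerate}
When they hold, $\delta$ is convex along segments in $\Omega$. The map $q:\Omega\to\overline\Omega$ is locally Lipschitz and is constant along the ray from $q(x)$ through $x$.
\end{lemma}
\begin{proof}
Assume (i). If $x_n\to x$, a limit of $b(q(x_n))$ lies on the sphere bounding $B_x$. By (R1) it cannot correspond to a point of $\Omega$, so $b\circ q$ is continuous. For $x'$ near $x$ we have $\delta(x')\le|b(x')-b(q(x))|$, with equality at $x$. Together with the same inequality for the reversed pair, this shows that $\delta$ is $C^1$, with unit gradient pointing away from $q(x)$. Integral curves of the gradient exist by Peano's theorem. Along them $\delta$ grows at unit speed, so they are radial segments and continue forever. The balls centred on such a ray exhaust $H_x$, which gives (ii).

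Assume (ii). The closed ball, minus its point of tangency, lies in $H_x$. This gives (i) and the constancy of $q$ along rays. Near $x$, the function $\delta$ dominates the distance to $\partial H_x$, with equality at $x$. Thus $\delta$ is convex along segments.

Let $x'$ be near $x$, and write $q=q(x)$ and $q'=q(x')$. By (R1), $b(q')\notin H_x$ and $b(q)\notin H_{x'}$. Adding the two corresponding inequalities gives
\[
|b(q)-b(q')|^2\le\langle b(x)-b(x'),\,b(q)-b(q')\rangle .
\]
So $b\circ q$ is locally $1$-Lipschitz, and the two half-spaces have nearby normals. The points $b(q)$ and $b(q')$ lie on the boundary of the lifted set $H_x\cup H_{x'}$. A path along that boundary gives $d(q,q')\le2|b(q)-b(q')|$.
\end{proof}

\subsection{Almost straight paths}
A \emph{bridge} is a path of finite positive length $\ell$ whose endpoints lie in $\partial\Omega$ and whose other points lie in $\Omega$. For a function $\varphi$, write $\Delta\varphi$ for its value at the end of the bridge minus its value at the start. The bridge is \emph{$\eps$-straight} if $|\Delta b|\ge(1-\eps)\ell$.

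\begin{lemma}[Chain lemma]\label{lem:chain}
Let $\varphi$ be a Lipschitz map from $\overline\Omega$ to a normed space, and let $Q,\eps>0$. If $|\varphi(q)-\varphi(q')|>Q\,d(q,q')$ for some $q,q'\in\partial\Omega$, then there is an $\eps$-straight bridge with $|\Delta\varphi|>Q\ell$.
\end{lemma}

The proof is given in Appendix~\ref{sec:app}. Straightness is useful because the first variation of length then depends only on the endpoints.

\begin{lemma}\label{lem:var}
Let $c$ be the $b$-image of an $\eps$-straight bridge, parametrised by arclength, with $\eps<1$. Put $e=\Delta b/|\Delta b|$. If $|f'|\le t$ almost everywhere, then
\[
\operatorname{length}(c+f)\le\ell+\langle e,\Delta f\rangle+\bigl(\tfrac12t^2+t\sqrt{2\eps}\bigr)\ell .
\]
\end{lemma}
\begin{proof}
We have $|c'+f'|\le1+\langle c',f'\rangle+\frac12|f'|^2$ and $\int|c'-e|^2=2(\ell-|\Delta b|)\le2\eps\ell$. Write $c'=e+(c'-e)$ and integrate.
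\end{proof}

\section{Flat manifolds with shallow holonomy}\label{sec:flat}

\subsection{Labels and boundary leaves}
After passing to a finite cover, let $M$ be a closed connected affine manifold with linear holonomy in the shallow group $L$. Put $\Gamma=\pi_1(M)$. The developing map $b:\Mt\to V$ makes $\Mt$ a Riemann domain. We assume that $\partial\Mt\ne\varnothing$ and seek a contradiction.

Let $K=L\cap\SO(V)$. The sphere $S=\Ad(K)u_0$ is identified with the visual boundary of $L/K$. For $u\in S$, let $N_u$ be the sum of the eigenspaces of $u$ with nonnegative eigenvalue, and let $\Pi_u$ be the orthogonal projection onto $N_u$. The map $u\mapsto N_u$ is $L$-equivariant. A point $m=\exp(ru)K$, with $r\ge0$, defines the norm $|v|_m=|\exp(-ru)v|$. Since $\lambda\le1$,
\begin{equation}\label{eq:norms}
|v|_m\le e^{r}|v|\quad(v\in V),\qquad |v|_m\le|v|\quad(v\in N_u).
\end{equation}

Choose a smooth equivariant map $m:\Mt\to L/K$, which exists because $L/K$ is contractible. The norms $|v|_x=|v|_{m(x)}$ form a $\Gamma$-invariant Riemannian metric on $\Mt$. By compactness of $M$, this metric is complete and $m$ is Lipschitz for it. Also, a $|\cdot|_x$-ball of fixed radius lifts through every $x$.

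Write $m(x)=\exp(ru)K$ and define the \emph{label} $\xi(x)=(1-e^{-r})u$. Spheres in $L/K$ grow at least like $\sinh r$ in every direction. Hence
\begin{equation}\label{eq:lipflat}
|d\xi(v)|\le Ce^{-r}|v|_x\le C|v|,\qquad\delta(x)\ge C^{-1}e^{-r}.
\end{equation}
Thus $\xi$ extends to a Lipschitz map on the completion of $\Mt$, and it takes values in $S$ on $\partial\Mt$. The boundary labels are the limits of $m$, so they are $\Gamma$-equivariant.

Put $\Pi(x)=\chi(r)\Pi_u$, where $\chi:[0,\infty)\to[0,1]$ is smooth, vanishes near $0$, and equals $1$ for large $r$. This is a Lipschitz function of $\xi(x)$, equal to $\Pi_\xi$ on the boundary.

\begin{lemma}\label{lem:flatflow}
Let $w:V\to V$ be affine. The vector field $W(x)=\Pi(x)w(b(x))$ is complete, and its flow carries bridges to bridges. Each endpoint keeps its label $\xi$ and moves by $\dot b=\Pi_\xi w(b)$. For $|t|\le1$, the displacement $f_t$ of $b$ satisfies $|df_t|\le C|t|$ over any bounded subset of $V$. The constant depends only on that subset and on a bound for the coefficients of $w$.
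\end{lemma}
\begin{proof}
The Euclidean speed grows at most linearly in $b$, so $b$ stays bounded in finite time. By~\eqref{eq:norms}, $|W|_x$ stays bounded too, which gives completeness. Along a trajectory we then have $|\dot r|\le C$ and $|\dot\xi|\le Ce^{-r}$. The field is Lipschitz over bounded sets, so Gronwall's lemma bounds $df_t$ and extends the flow to endpoints. Letting $r\to\infty$ in the two estimates shows that endpoints stay on the boundary with constant label.
\end{proof}

\subsection{The boundary leaves are parallel}

\begin{lemma}\label{lem:transverse}
There is $c>0$ such that, for all $u,u'\in S$ and all unit vectors $e$,
\[
|(\Pi_{u'}-\Pi_u)e|+|u-u'|\,|\Pi_{u'}e|^2\ge c\,|u-u'|.
\]
\end{lemma}
\begin{proof}
Since $\|\Pi_u-\Pi_{u'}\|\le C|u-u'|$, it is enough to treat $e\perp N_{u'}$. The group $L$ is transitive on pairs of distinct points of $S$, and $N_{u_0}+N_{-u_0}=V$. Hence $\Pi_ue\ne0$ whenever $u\ne u'$. By compactness, it remains to check the derivative along the diagonal.

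Write $V=V^+\oplus V^0\oplus V^-$ for the eigenspaces of $u_0$. A nonzero tangent vector to $S$ at $u_0$ corresponds to a nonzero $n=n_1+n_2$, where $[u_0,n_j]=-jn_j$. We must show that the map $V^+\oplus V^0\to V^-$ induced by $n$ is onto. Each nonzero $n_j$ belongs to an $\mathfrak{sl}_2$-triple whose semisimple element is $2u_0/j$. Integrality of weights gives $\lambda\in\{\frac12,1\}$, and $n_2=0$ if $\lambda=\frac12$.

If $\lambda=1$, a nonzero $n_1$ maps $V^0$ onto $V^-$, and a nonzero $n_2$ maps $V^+$ onto $V^-$. If $\lambda=\frac12$, then $n_1$ maps $V^+$ onto $V^-$. This proves the claim.
\end{proof}

\begin{theorem}\label{thm:parallel}
The label $\xi$ is constant on $\partial\Mt$.
\end{theorem}
\begin{proof}
Let $Q$ be the supremum of $|\xi(q)-\xi(q')|/d(q,q')$ over distinct boundary points. It is finite by~\eqref{eq:lipflat}. Suppose that $Q>0$. For $Q/2<Q'<Q$ and $\eps<\frac12$, Lemma~\ref{lem:chain} gives an $\eps$-straight bridge from a point $q$ to a point $q'$ with $|\Delta\xi|>Q'\ell$. Since $S$ is bounded, so is $\ell$. The constants below do not depend on $Q'$, $\eps$ or the bridge.

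Take $b(q)$ as origin. Let $\Pi,\Pi'$ be the projections at $q,q'$, and put $e=\Delta b/|\Delta b|$. Choose a unit vector $s$ with $\langle(\Pi'-\Pi)e,s\rangle=|(\Pi'-\Pi)e|$. Apply Lemma~\ref{lem:flatflow} with $w(b)=-s-\langle e,b\rangle e$. The quantities $|\Delta\xi|$, $|\Delta b|$ and $\ell$ are comparable, so Lemma~\ref{lem:transverse} gives
\[
\langle e,W(q')-W(q)\rangle=-|(\Pi'-\Pi)e|-|\Delta b|\,|\Pi'e|^2\le-c\ell .
\]
The two endpoints solve affine differential equations whose coefficients and initial values differ by $O(\ell)$. Therefore $\Delta f_t=t(W(q')-W(q))+O(t^2\ell)$. By Lemma~\ref{lem:var}, the bridge at time $t$ has length at most
\[
\bigl(1-ct+C(t^2+t\sqrt\eps)\bigr)\ell,
\]
while $\Delta\xi$ is unchanged. Fix $t$ small, and then $\eps$, so that this factor is at most $1-ct/2$. We obtain $Q\ge Q'/(1-ct/2)$, which is false for $Q'$ close to $Q$.
\end{proof}

\begin{corollary}\label{cor:foliated}
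The linear holonomy fixes the common boundary label $\xi$. Every constant vector field in $N=N_\xi$ is complete on $\Mt$.
\end{corollary}
\begin{proof}
The first assertion follows from equivariance. Let $v\in N$, and let $q$ be a contact point of $B_x$. The field $W=\Pi(\cdot)v$ is globally Lipschitz and equals $v$ on the boundary, so $|W(x)-v|\le C\delta(x)$. Apply its flow to the radius from $x$ to $q$. For small $t$ of either sign, this gives $\delta(x+tv)\le(1+C|t|)\delta(x)$, with $C$ independent of $x$. Hence $\delta$ decays at most exponentially along lines in the direction $v$, and these lines never reach the boundary.
\end{proof}

\subsection{The volume obstruction}

\begin{proof}[Proof of Theorem~\ref{thmC}]
By Corollary~\ref{cor:foliated}, $N$ acts on $\Mt$ by translations. Thus $\Mt\cong\Omega\times N$, where $\Omega$ is a Riemann domain over $V/N$ with nonempty boundary. The stabiliser of $\xi$ acts on $V/N$ by similarities, since only one weight occurs there. Hence $\Gamma$ acts on $\Omega$ by similarities, and the translates of a compact set cover $\Omega$. For the rest of the proof, $b$, $\delta$ and $B_x$ refer to $\Omega$.

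We verify condition (ii) of Lemma~\ref{lem:half} by Fried's argument~\cite{Fried}. Let $q$ be a contact point of $B_x$, with inner unit normal $\nu$. Take $x_n\in B_x$ over $b(q)+t_n\nu$, where $t_n\to0$, so that $\delta(x_n)=t_n$. After extraction there are $\gamma_n\in\Gamma$ such that $y_n=\gamma_n^{-1}x_n$ converges to some $y\in\Omega$, and such that the orthogonal parts $O_n$ of $\gamma_n$ converge to some $O$. The similarity ratio of $\gamma_n$ is $t_n/\delta(y_n)$, which tends to zero.

The balls $\gamma_n^{-1}B_x$ converge to a half-space $H$ with inner normal $O^{-1}\nu$, whose boundary is at distance $\delta(y)$ from $b(y)$. By (R2), $H$ lifts through $y$. For large $n$ the half-space $\gamma_nH$ lifts through $x_n$. Its normal tends to $\nu$, and its boundary passes within $O(t_n)$ of $b(q)$. By (R1) it contains $x$ for large $n$. The limit of these half-spaces is tangent to $B_x$ at $b(q)$, and it lifts by (R2).

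Lemma~\ref{lem:half} now gives an equivariant, locally Lipschitz map $b\circ q:\Omega\to V/N$. It is constant along rays, so its differential is almost nowhere surjective. A partition of unity on $M$ lifts it to an equivariant, locally Lipschitz map $s:\Mt\to V$. Then $s^*\vol=0$ almost everywhere. The maps $s$ and $\dev$ are equivariantly homotopic along segments, and the holonomy preserves $\vol$. Stokes' theorem gives
\[
0<\int_M\dev^*\vol=\int_Ms^*\vol=0 .
\]
This contradiction shows that $\partial\Mt$ is empty.
\end{proof}

\section{The Levi inequality on $\SL(2,\C)$}\label{sec:levi}

\subsection{Slices and labels}
Let $M$ be a closed connected manifold modelled on $G=\SL(2,\C)$, with $G\times G$ acting by left and right multiplication. Write $\dev(\gamma x)=\rho_1(\gamma)\dev(x)\rho_2(\gamma)^{-1}$. The pair $(\rho_1,\rho_2)$ is defined up to a common sign, which plays no role.

Let $\mathbf H^3=\{(\xi,h):\xi\in\C,\ h>0\}$ be hyperbolic space. Its points define an equivariant family of norms on the Lie algebra of $G$. For a quadratic vector field $Y(z)\partial_z$,
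\begin{equation}\label{eq:Ynorm}
\|Y\|_{(\xi,h)}\asymp|Y(\xi)|/h+|Y'(\xi)|+h|Y''|.
\end{equation}
Choose a smooth $\rho_2$-equivariant map $m:\Mt\to\mathbf H^3$, and put
\[
|v|_x=\|\dev(x)^{-1}\,d\dev(v)\|_{m(x)}.
\]
This is a $\Gamma$-invariant Riemannian metric. As before, it is complete and $m$ is Lipschitz for it. Moreover, the points $\dev(x)\exp Y$ with $\|Y\|_{m(x)}$ below a fixed bound lift through $x$.

We may replace $(\dev,m)$ by $(g_1\dev g_2^{-1},g_2m)$ without changing any of these constants. A \emph{slice} is a connected component of $\dev^{-1}(\T)$, after some such replacement. Equivalently, it is a component of the preimage of a coset of a maximal unipotent subgroup. The coordinate $b$ makes it a Riemann domain over $\C$.

At a point with $\dev(x)=T_bp$, where $p\in P$, define
\[
(\xi(x),h(x))=p\cdot m(x),\qquad\eta(x)=b+\xi(x).
\]
Right translation by $p^{-1}$ turns the component over $\T p$ into a slice and preserves these functions. Along a slice we have $|v|_x\asymp|db(v)|/h$. Hence, with one constant for all slices,
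\begin{equation}\label{eq:lipslice}
|d\xi|+|dh|\le C|db|,\qquad\delta\ge C^{-1}h .
\end{equation}
So $\xi,\eta,h$ extend to the completion of a slice, and $h=0$ on its boundary. The pair $(\xi,\eta)$ is the \emph{label} of a boundary point.

We use three normalisations. Multiplying by elements of $\T$ on both sides translates $\xi$ and $\eta$ independently. Conjugating by a dilation multiplies $b,\xi,\eta$ by a common complex number. Finally, \emph{inversion} replaces $(\dev,m)$ by $(\dev^{-1},\dev\cdot m)$. This gives a structure of the same kind, with the same slices, in which $\xi$ and $\eta$ are exchanged.

\subsection{Transport between slices}
For $p=\exp Z\in P$ near the identity, write $|p|=\|Z\|$ for a fixed norm. The next lemma shows that boundary points obey~\eqref{eq:stream}.

\begin{lemma}\label{lem:transport}
For every $R$ there are $C,t_0>0$ with the following property. Let $U$ be the subset $\{|\xi|+h<R\}$ of a slice. For $|p|\le t_0$ there is a map $\phi_p:U\to\dev^{-1}(\T p)$, depending continuously on $p$, such that $\phi_1$ is the identity and:
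\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item $b\circ\phi_p=b+f$, with $|df|\le C|p|$;
\item a path of finite length in $U$ ending at a boundary point $q$ with label $(\xi,\eta)$ is sent to a path ending at a boundary point $q_p$ with label $(p\xi,\eta)$, so that $b(q_p)=\eta-p\xi$;
\item the map $\phi_{p^{-1}}$ of the new slice undoes $\phi_p$.
\end{enumerate}
\end{lemma}
\begin{proof}
View $Z$ as a quadratic vector field vanishing at $0$. On $\dev^{-1}(\T P)$, where $\dev=T_b\tilde p$, consider the flow
\[
\dot{\tilde p}=Z\tilde p,\qquad\dot b=-Z(\xi(x)).
\]
Its speed at $x$ is the norm at $(\xi,h)$ of the vector field $Z(z)-Z(\xi)$. This field vanishes at $\xi$. By~\eqref{eq:Ynorm}, the speed is $O(\|Z\|)$ as long as $|\xi|+h\le2R$.

The point $(\xi,h)=\tilde p\cdot m(x)$ moves under the Killing field $Z$ and through the Lipschitz map $m$. Consequently
\[
\dot\xi=Z(\xi)+O(h\|Z\|),\qquad\dot h=O(h\|Z\|),\qquad\dot\eta=O(h\|Z\|).
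\]
For small $Z$, completeness of the invariant metric shows that the time-one map $\phi_p$ is defined on $U$. It changes $h$ by a bounded factor. Assertion (a) follows from~\eqref{eq:lipslice} and Gronwall's lemma. Letting $h\to0$ in the displayed equations gives (b), and reversing time gives (c).
\end{proof}

\subsection{The extremal argument}

\begin{theorem}\label{thm:levi}
For any two boundary points $q,q'$ of a slice,
\[
|\xi(q)-\xi(q')|+|\eta(q)-\eta(q')|\le d(q,q').
\]
\end{theorem}
\begin{proof}
Let $Q$ be the supremum of the left side divided by the right side, over all slices and all pairs of distinct boundary points. It is finite by~\eqref{eq:lipslice}. Suppose that $Q>1$, and let $(1+Q)/2<Q'<Q$.

Apply Lemma~\ref{lem:chain} to $\varphi=(\xi,\eta)$, with the sum norm. We obtain an $\eps$-straight bridge with $|\Delta\xi|+|\Delta\eta|>Q'\ell$. Normalise so that $\ell=1$ and the initial label is $(0,0)$. Then $|\xi|+h$ is uniformly bounded on the bridge. Put
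\[
\zeta=\frac{\Delta\xi}{\Delta b},\qquad A=|\zeta|+|1+\zeta|=\frac{|\Delta\xi|+|\Delta\eta|}{|\Delta b|}>Q'.
\]

Transport the bridge by the Levi element $p(z)=e^{tw}z$, where $|w|=1$ and $t>0$. By Lemma~\ref{lem:transport}(b), the quantity $|\Delta\xi|+|\Delta\eta|$ is multiplied by $1+t\Re(w)|\zeta|/A+O(t^2)$. Also $\Delta f=-tw\Delta\xi+O(t^2)$. By Lemma~\ref{lem:var}, the new length is at most $1-t\Re(w\zeta)+O(t^2+t\sqrt\eps)$. The ratio is therefore multiplied by at least
\[
1+t\Re\bigl(w(\zeta+|\zeta|/A)\bigr)-C(t^2+t\sqrt\eps).
\]
Since $A\le1+2|\zeta|$, we have
\[
\bigl|\zeta+|\zeta|/A\bigr|\ge|\zeta|(1-1/A)\ge\frac{(A-1)^2}{2A}\ge c>0,
\]
with $c$ depending only on $Q$. Choose $w$ so that the real part above is at least $c$. Fix $t$ small, and then $\eps$, so that the factor is at least $1+ct/2$. Then $Q\ge(1+ct/2)Q'$, which is false for $Q'$ close to $Q$.
\end{proof}

\section{Complete leaves and completeness on $\SL(2,\C)$}\label{sec:complete}

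Call $x\in\Mt$ \emph{$P$-complete} if every path in the coset $\dev(x)P$ starting at $\dev(x)$ lifts to a path starting at $x$. We first find an open set of such points, after a suitable normalisation. We then show that it is all of $\Mt$.

We shall use Palais' theorem~\cite{Palais}: a finite-dimensional Lie algebra of vector fields that is generated by complete fields consists of complete fields, and integrates to an action of the simply connected group. Apply it to the pullbacks of left-invariant fields on $G$. If the complete ones generate the Lie algebra, then $G$ acts on $\Mt$ and $\dev$ is a diffeomorphism. This happens when every slice has empty boundary. We therefore assume that some slice has nonempty boundary.

\subsection{Discs with two contact points}
For $0<s\le\frac14$, consider the open rhombus
\[
K_s=\{b:\psi_s(b)>0\},\qquad\psi_s(b)=s\min(\Re b,1-\Re b)-|\Im b| .
\]
Its \emph{tips} are $0$ and $1$. Suppose that $K_s$ lifts to a slice and that its tips are contact points $q,q'$. Normalise the label of $q$ to be $(0,0)$.

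For small $p$, a slightly thinner rhombus persists in the new slice, with tips $q_p,q'_p$. Indeed, compose $b\mapsto b+f(b)$ with the complex affine map that returns the tips to $0$ and $1$. The result has the form $b\mapsto b+\tilde f(b)$, with $\tilde f(0)=\tilde f(1)=0$ and $\Lip(\tilde f)\le C|p|$. It is injective on $K_s$. By the contraction principle, its image contains $K_{s-C'|p|}$. This lift depends continuously on $p$.

\begin{lemma}\label{lem:pure}
In this situation, $\xi(q')=0$ or $\eta(q')=0$.
\end{lemma}
\begin{proof}
Let $(\xi,\eta)$ be the label of $q'$, and take $p(z)=az$ with $a$ near $1$. The persistent rhombus joins $q_p$ to $q'_p$ by a segment. Theorem~\ref{thm:levi} gives $|a\xi|+|\eta|\le|\eta-a\xi|$. Equality in the triangle inequality for an open set of values of $a$ forces $\xi\eta=0$.
\end{proof}

After inversion, if necessary, we may assume that both tips have $\xi=0$. Their positions are then unaffected by $P$. The Levi inequality shows that the whole rhombus is unaffected.

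\begin{proposition}\label{prop:rhombus}
If $K_s$ lifts and both tips are contact points with $\xi=0$, then every point of $K_s$ is $P$-complete.
\end{proposition}
\begin{proof}
It is enough to find $t_1>0$, depending only on $s$, such that for $|p|\le t_1$ the same rhombus $K_s$ lifts over $\T p$, extending the persistent one. Its tips again have $\xi=0$. We can then iterate along any path in $P$.

Choose $t_1$ so that $K_{s/2}$ persists. Fix $p$, and let $s'\in[s/2,s]$ be the largest opening to which this lift extends. Suppose that $s'<s$. For small $\eps>0$ the rhombus $K_{s'+\eps}$ does not lift. Hence the lift of some vertical segment issuing from the interval $(0,1)$ stops at a boundary point $r$, with position $\beta=b(r)\in K_{s'+\eps}$.

Put $\tau=\min(\Re\beta,1-\Re\beta)$. The point $r$ is at distance at most $\eps\tau$ from the closure of the lifted set $K_{s'}$. Therefore
\[
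d(q_p,r)\le|\beta|+2\eps\tau,\qquad d(r,q'_p)\le|\beta-1|+2\eps\tau .
\]
The labels of $q_p$, $q'_p$ and $r$ are $(0,0)$, $(0,1)$ and $(\xi,\beta+\xi)$, where $\xi=\xi(r)$. Let $e,e'$ be the unit vectors along $\beta$ and $\beta-1$. Applied to the two pairs, Theorem~\ref{thm:levi} yields
\[
|\xi|+\langle\xi,e\rangle\le2\eps\tau,\qquad|\xi|+\langle\xi,e'\rangle\le2\eps\tau .
\]
Since $s\le\frac14$, we have $|e+e'|\le1$. Adding the two inequalities gives $|\xi|\le4\eps\tau$.

Now transport the vertical segment back by $p^{-1}$. Its endpoint moves by at most $C|p|\eps\tau$. By Lemma~\ref{lem:transport}(a), its point at distance $y$ from the endpoint moves by at most $C|p|(\eps\tau+y)$. The function $\psi_s$ is $2$-Lipschitz. At the transported point it is therefore at least
\[
(s-s'-\eps)\tau+y-2C|p|(\eps\tau+y).
\]
This is positive if $2Ct_1<1$ and $\eps$ is small. So the transported path develops into $K_s$, endpoint included. It starts in the original lift of $K_s$, by Lemma~\ref{lem:transport}(c), and it ends on the boundary. This contradicts (R1).
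\end{proof}

\subsection{Discs with one contact point}

\begin{proposition}\label{prop:single}
Suppose that no disc $B_x$ in any slice has two contact points. Then every slice has at most one boundary point.
\end{proposition}
\begin{proof}
Lemma~\ref{lem:half} applies to every slice with nonempty boundary. By (R3), it suffices to show that the map $x\mapsto q(x)$ is constant on such a slice. Suppose that it is not.

The maps $b\circ q$ and $\xi\circ q$ are locally Lipschitz. So along some segment there is a point $x$ at which both are differentiable and $b\circ q$ has nonzero derivative. That derivative is tangent to $\partial H_x$, because the nearby contact points develop outside $H_x$. Normalise so that $q(x)$ has label $(0,0)$ and $H_x$ is the upper half-plane. Let $\mu$ be the quotient of the derivatives of $\xi\circ q$ and $b\circ q$. The corresponding quotient for $\eta$ is $1+\mu$. Using inversion if necessary, we may assume that $|\mu|\ge\frac12$.

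Fix $\eps>0$ and dilate by a large factor. Each $\sigma\in[-3,3]$, viewed as a point of $\overline{H_x}$, is then within intrinsic distance $\eps$ of a boundary point with
\[
b=\sigma+O(\eps),\qquad\xi=\mu\sigma+O(\eps).
\]
To see the distance bound, join the nearby contact point $q(x')$ to $H_x$ by a vertical segment inside $H_{x'}$.

Transport the half-disc $H_x\cap\{|b|<3\}$ by $p(z)=z/(1+cz)$, where $c\mu^2=i\kappa$ and $\kappa>0$ is small. By Lemma~\ref{lem:transport}(b), the point $\sigma$ of its diameter moves to
\[
\sigma+i\kappa\sigma^2+O(E),\qquad E=\kappa^2+\eps,
\]
and it remains within $O(\eps)$ of the boundary. The map $b\mapsto b+f(b)$ is injective on the half-disc and is $O(\kappa)$-close to the identity. Its image is a lifted set containing
\[
\{b:|\Re b|<2,\ \kappa(\Re b)^2+CE<\Im b<1\}.
\]
For small $\kappa$ and $\eps\le\kappa^2$, this region contains the segment from $-1+2\kappa i$ to $1+2\kappa i$. At its midpoint $\delta\ge2\kappa-O(\kappa^2)$. At both ends $\delta\le\kappa+O(\kappa^2)$, as one sees by descending vertically. This contradicts the convexity of $\delta$ in the new slice.
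\end{proof}

\begin{corollary}\label{cor:open}
After a normalisation, the set of $P$-complete points has nonempty interior.
\end{corollary}
\begin{proof}
A disc with two contact points contains a rhombus with those tips. In that case apply Lemma~\ref{lem:pure} and Proposition~\ref{prop:rhombus}.

Otherwise, take a slice with a single boundary point $q$ and normalise its label to $(0,0)$. Then $\delta=|b|$ on the slice, and after a dilation the disc $D=\{|b-1|<1\}$ lifts with contact point $q$. For $p$ in a fixed neighbourhood of the identity, the new slice has the boundary point $q_p$, with label $(0,0)$. By Proposition~\ref{prop:single} it has no other. So $D$ lifts again. By iteration, the points of $D$ are $P$-complete.

In both cases, the $P$-orbits of these points fill an open set.
\end{proof}

\subsection{Continuation and the volume obstruction}
The next step uses the plurisubharmonicity of the Hartogs radius, which we verify directly.

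\begin{proposition}\label{prop:all}
Every point of $\Mt$ is $P$-complete.
\end{proposition}
\begin{proof}
Let $\mathcal S$ be the interior of the set of $P$-complete points, and take $x\in\mathcal S$. After left translation, $\dev(x)=1$. The universal cover $\widetilde P$ is biholomorphic to $\C^2$, and $xp$ is defined for all $p\in\widetilde P$. Let $\delta(p)\in(0,\infty]$ be the radius of the largest lifted disc centred at $xp$ in the slice over $\T p$. This function is lower semicontinuous. It is bounded below, because the points $xT_b$ with $b$ small are also $P$-complete.

Suppose that $\delta(p)<\infty$, and let $q$ be a contact point with label $(\xi,\eta)$. Transport the radius from $xp$ to $q$ by a small $p'\in P$. The new path starts near the new centre and ends at position $\eta-p'\xi$. By Lemma~\ref{lem:transport}(a), its tangent stays close to the direction of the old radius. So it develops into the closed disc of radius $|\eta-p'\xi|$ about $0$. By (R1),
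\[
\delta(p'p)\le|\eta-p'\xi|,
\]
with equality at $p'=1$. Thus $-\log\delta$ is touched from below by a pluriharmonic function at every point where it is finite. It is therefore plurisubharmonic. Being bounded above on $\C^2$, it is constant.

It follows that the whole lifted disc $\{xT_b:|b|<\delta(1)\}$ consists of $P$-complete points. The radius of this disc is locally bounded below as $x$ varies in $\Mt$. Hence $\mathcal S$ contains a neighbourhood of $x$ of locally uniform size, and $\mathcal S$ is closed. It is nonempty by Corollary~\ref{cor:open}, so $\mathcal S=\Mt$.
\end{proof}

\begin{theorem}\label{thm:group}
Every closed manifold modelled on $(G\times G,G)$, with $G=\SL(2,\C)$, is complete.
\end{theorem}
\begin{proof}
Suppose that $M$ is incomplete. By Proposition~\ref{prop:all}, the left-invariant fields from the Lie algebra of $P$ are complete on $\Mt$. The same holds for each conjugate $\rho_2(\gamma)P\rho_2(\gamma)^{-1}$. Two distinct conjugates generate $G$, so Palais' theorem shows that $\rho_2(\Gamma)\subset P$. Hence $\Gamma$ permutes the $\widetilde P$-orbits.

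Let $\Sigma$ be the space of these orbits. The map $\pi(x)=\dev(x)\cdot0$ descends to a local homeomorphism $\pi:\Sigma\to\PP^1$, with charts given by small discs in slices transverse to the orbits. If two such lifted discs lie over the same disc of $\PP^1$ and meet a common orbit, uniqueness of lifts shows that they meet the same orbits. Thus $\Sigma$ is Hausdorff. It is a simply connected Riemann surface, since $\Mt$ is simply connected and the orbits are connected. The group $\Gamma$ acts on it holomorphically, and $\pi$ is $\rho_1$-equivariant.

If $\Sigma$ is compact, then $\pi$ is an isomorphism and $\dev$ is a covering, contrary to our assumption. So we may identify $\Sigma$ with the unit disc or with $\C$. Put $w^*=1/\bar w$ in the first case and $w^*=\infty$ in the second. Let $F_w$ be the M\"obius transformation that agrees with $\pi$ to second order at $w$, and define $\pi^-(w)=F_w(w^*)$. Automorphisms of $\Sigma$ are M\"obius transformations commuting with $w\mapsto w^*$. Hence $\pi^-$ is smooth and $\rho_1$-equivariant, and $\pi^-(w)\ne\pi(w)$ for all $w$.

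Let $Y_w$ be the element of the Lie algebra of $G$ that vanishes at $\pi(w)$ and $\pi^-(w)$ and has derivative $1$ at $\pi(w)$. Define a vector field on $\Mt$ by giving it the developed value $Y_w\dev(x)$ at each point $x$ of the orbit $w$. It is $\Gamma$-invariant and tangent to the orbits.

In the coordinates $T_bp$, Haar measure on $G$ is the product of Lebesgue measure in $b$ and right Haar measure on $P$. Our field preserves $b$. On each fibre it generates left multiplication by a one-parameter subgroup of $P$ conjugate to $z\mapsto e^tz$. Since $P$ is not unimodular, the field has constant nonzero divergence. It descends to the closed manifold $M$, where the divergence must have integral zero. This is the required contradiction.
\end{proof}

\section{Consequences and remaining cases}\label{sec:cons}

\subsection{Uniformization}

\begin{proof}[Proof of Theorems~\ref{thmA} and~\ref{thmB}]
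Completeness is unchanged under finite covers. In curvature zero, a finite cover has linear holonomy in $\SO(3,\C)$. This group is shallow on $\C^3$, with eigenvalues $1,0,-1$, so Theorem~\ref{thmC} applies. In nonzero curvature, rescale the metric so that the model is $\SL(2,\C)$. Its isometry group is $\mathrm O(4,\C)$, whose identity component is the image of $G\times G$. Theorem~\ref{thm:group} applies to a finite cover. This proves Theorem~\ref{thmA}.

The developing maps are holomorphic. Theorem~\ref{thmB} follows by applying Theorem~\ref{thmA} to the finite cover supplied by~\cite{DZ}.
\end{proof}

Grunewald and Margulis proved that an affine crystallographic group is virtually polycyclic if its linear part lies in a reductive group of real rank at most one~\cite{GM}. Theorem~\ref{thmC} allows us to apply their result without assuming completeness.

\begin{corollary}
A closed affine manifold with linear holonomy in a shallow group is aspherical and has virtually polycyclic fundamental group. This applies to closed flat Hermite--Lorentz manifolds and to compact flat holomorphic Riemannian threefolds.\qed
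\end{corollary}

\subsection{Further questions}
The general Markus conjecture is not settled here, even for linear holonomy of rank one. When a weight exceeds the indivisible root, the first estimate in~\eqref{eq:lipflat} gives only H\"older continuity of the labels. The extremal ratio may then be infinite. Can the boundary leaves still be shown to be parallel? For group manifolds, Proposition~\ref{prop:all} uses the complex structure of $\SL(2,\C)$. Does Theorem~\ref{thm:group} extend to $\SO(n,1)$ for $n\ge4$, and to the other groups of rank one?

\appendix
\section{The chain lemma}\label{sec:app}

We prove Lemma~\ref{lem:chain}. The main step is the following assertion: for every $\kappa>0$ there is a finite chain of bridges from $q$ to $q'$, of lengths $\ell_j$, such that
\begin{equation}\label{eq:chain}
\sum_j\ell_j\le d(q,q')+\kappa,\qquad\sum_j\bigl(\ell_j-|\Delta_jb|\bigr)\le\kappa .
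\end{equation}

\paragraph{Step 1: a minimising path away from the boundary.}
Choose $x,x'\in\Omega$ joined to $q,q'$ by paths of length less than $\kappa_1$ that lie in $\Omega$ except for one endpoint. For small $\rho>0$, let $D_\rho$ be the infimum of the lengths of paths from $x$ to $x'$ in $\Omega_\rho=\{\delta\ge\rho\}$. Then $D_\rho$ decreases to $d(x,x')$ as $\rho\to0$.

The closed $\rho/2$-neighbourhood of a compact subset of $\Omega_\rho$ is compact. By induction, paths of bounded length in $\Omega_\rho$ starting at $x$ stay in a compact set. So there is a minimising path $c:[0,D_\rho]\to\Omega_\rho$, parametrised by arclength. It is straight on every interval where $\delta>\rho$.

\paragraph{Step 2: an inscribed polygon.}
Fix a large number $k$. Put $\sigma_0=0$. Let $\sigma_{j+1}$ be the first $\sigma\ge\sigma_j+k\rho$ with $\delta(c(\sigma))=\rho$, or $D_\rho$ if there is none. Let $c_1$ be the polygon that is affine on each interval $[\sigma_j,\sigma_{j+1}]$ and agrees with $b\circ c$ at the nodes.

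On each such interval, the unit tangent of $b\circ c$ is constant outside a subinterval of length at most $k\rho$. Hence $|b\circ c-c_1|\le2k\rho$. With $\theta=1/(4k)$, the path $(1-\theta)\,b\circ c+\theta c_1$ stays within $\rho/2$ of $b\circ c$. It lifts through the balls $B_{c(\sigma)}$ to a path from $x$ to $x'$ in $\Omega_{\rho/2}$. Convexity of length gives
\[
D_\rho-\operatorname{length}(c_1)\le4k\,(D_\rho-D_{\rho/2}).
\]
For fixed $k$, the right side tends to zero with $\rho$.

\paragraph{Step 3: attaching the nodes to the boundary.}
There are at most $D_\rho/(k\rho)$ interior nodes. Join each of them to a contact point by a radius of length $\rho$, and join $x,x'$ to $q,q'$ by the chosen paths. The pieces of $c$, extended at both ends in this way, form a chain of bridges. Its total length is at most $D_\rho+2D_\rho/k+2\kappa_1$. The second sum in~\eqref{eq:chain} is at most
\[
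4k\,(D_\rho-D_{\rho/2})+4D_\rho/k+4\kappa_1 .
\]
Choosing first $\kappa_1$, then $k$, and then $\rho$ proves~\eqref{eq:chain}.

\paragraph{Step 4: choosing one bridge.}
Put $\Lambda=\Lip(\varphi)/\eps$. For sufficiently small $\kappa$, the hypothesis of the lemma and~\eqref{eq:chain} give
\[
\sum_j\Bigl(|\Delta_j\varphi|-Q\ell_j-\Lambda\bigl(\ell_j-|\Delta_jb|\bigr)\Bigr)>0 .
\]
Some term is positive. For that bridge, $|\Delta\varphi|>Q\ell$. Moreover $\Lambda(\ell-|\Delta b|)<|\Delta\varphi|\le\Lip(\varphi)\,\ell$, so the bridge is $\eps$-straight.\qed

\end{document}
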